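\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\gen}{\mathbf{g}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Stable spheres, Morse index, and generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic metric on a closed orientable $3$-manifold, every stable minimal $2$-sphere is approached by embedded minimal surfaces of a fixed genus whose Morse index goes to infinity. Among metrics with $\Scal>0$ that have a stable sphere, index bounds fail on an open and dense set. On any closed $3$-manifold and in any prescribed genus, they fail generically on a nonempty open set of metrics. Finally, a generic metric near a flat $3$-torus has embedded minimal tori with bounded curvature and unbounded index. Hence a conjecture of Colding and De Lellis is false for Baire generic metrics.
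\end{abstract}

\maketitle

\section{Introduction}

We show that in a generic closed $3$-manifold a single stable minimal $2$-sphere rules out Morse index bounds for embedded minimal surfaces of some fixed genus. Neither symmetry nor a curvature assumption is needed.

Unless we say otherwise, minimal surfaces are closed, connected and embedded, and a surface of genus $\gen$ is orientable. \emph{Generic} means belonging to a countable intersection of $C^\infty$ open dense sets. A \emph{stable sphere} is a stable minimal $2$-sphere, or a minimal projective plane whose double cover is stable. In the second case strict stability also refers to the cover.

Pitts and Rubinstein asked whether the genus bounds the index in a fixed $3$-manifold. It does when $\Ric>0$, by \cite{ChSc}. Counterexamples on every $3$-manifold were found by Colding--Hingston \cite{CH} for tori, by Hass--Norbury--Rubinstein \cite{HNR} for spheres, and by Colding--De Lellis \cite{CDL} for every genus. The surfaces of \cite{CDL} accumulate on a strictly stable sphere, and the metric can have $\Scal>0$ whenever the manifold allows it. All of these are specially built metrics.

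Two later results concern open or generic sets of metrics. Qiu and Yin \cite{QY} recently used a gluing construction to find an open set of metrics on $\mathbf{RP}^3$, near a rotationally symmetric one, whose lifts to $\SS^3$ have minimal spheres of unbounded index. Song and Zhou \cite{SZ} proved that generically any two-sided stable minimal surface is approached by minimal surfaces of unbounded index, with no control on their genus. Our main result supplies that control when the stable surface is a sphere:

\begin{Thm}\label{t:main}
For a generic metric on a closed orientable $3$-manifold the following holds. For every stable sphere $\Gamma$ there are an integer $\gen$ and minimal surfaces $\Sigma_i$ of genus $\gen$, disjoint from $\Gamma$, with $\operatorname{dist}(\Sigma_i,\Gamma)\to0$ and Morse index going to infinity. Their curvature is unbounded in every neighborhood of $\Gamma$.
\end{Thm}

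Meeks conjectured that a generic metric has no stable minimal $2$-sphere if and only if its universal cover has index bounds in every genus (\cite[Conjecture 3.26]{Me}; see \cite{QY}). The examples of \cite{QY} disprove the ``only if'' part. Passing to a finite cover does not lower the index, so Theorem \ref{t:main} proves the ``if'' part when the fundamental group is finite.

If $\pi_2(M)\ne0$, then every metric has a stable sphere by \cite{MY}. Thus:

\begin{Cor}
If $M^3$ is closed and orientable and $\pi_2(M)\neq0$, then a generic metric on $M$ has minimal surfaces of a fixed genus without Morse index bounds.
\end{Cor}

With positive scalar curvature the genericity condition is explicit:

\begin{Thm}\label{t:psc}
Let $M^3$ be closed and orientable with $\Scal>0$. Suppose that $M$ has a stable sphere and that all its stable spheres are strictly stable. Then there are $A,C,G>0$ such that for every large integer $K$ there is a minimal surface of genus at most $G$ whose area is within $C$ of $KA$. The Morse index of these surfaces goes to infinity.

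The strict stability hypothesis holds on an open and dense set of metrics with $\Scal>0$, which contains all the bumpy ones.
\end{Thm}

In these theorems the genus depends on the metric. On suitable open sets it can be prescribed:

\begin{Thm}\label{t:genus}
For every closed $3$-manifold $M$ and every $\gen\ge0$ there is a nonempty open set of metrics in which a generic metric has minimal surfaces of genus $\gen$ with Morse index going to infinity. When $\gen=0$ this holds for every metric in the open set, and these metrics can be taken with $\Scal>0$ if $M$ carries such a metric.
\end{Thm}

The surfaces of Theorem \ref{t:main} have singular limits. It was conjectured in \cite{CDL} that, for a suitable notion of genericity, this is the only way in which index bounds can fail: a sequence of fixed genus whose limits are smooth laminations should have bounded index. No residual set of metrics has this property:

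\begin{Thm}\label{t:torus}
A generic metric in a neighborhood of the standard flat metric on $\TT^3=\RR^3/\ZZ^3$ has minimal tori with uniformly bounded curvature and Morse index going to infinity. Every limit of these tori is a smooth minimal lamination.
\end{Thm}

We prove the first three theorems by min-max. Following Song \cite{So}, we attach a long cylinder along the stable sphere, whose area is $A$. The $K$-th Almgren--Pitts width of the resulting manifold is close to $KA$, but it comes with no genus bound. The main new point is a $K$-parameter sweepout whose part above the level $(K-1)A$ has genus bounded independently of $K$. We apply Simon--Smith min-max to that part alone.

Sections \ref{s:neck} and \ref{s:family} construct the cylinder and the family, and Section \ref{s:minmax} proves Theorems \ref{t:main} and \ref{t:psc}. Sections \ref{s:genus} and \ref{s:torus} prove Theorems \ref{t:genus} and \ref{t:torus}. Section \ref{s:questions} lists what we have not proved.

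We write $|\Sigma|$ for area and $L=\Delta+|\mathrm{II}|^2+\Ric(\nu,\nu)$ for the Jacobi operator. The Morse index is the index of the form $-\int u\,Lu$. A metric is \emph{bumpy} if no closed immersed minimal surface has a nonzero Jacobi field. Bumpy metrics are generic \cite{Wh2}. They have only countably many minimal surfaces, since each one is isolated.

\section{The metric near the stable $2$-spheres}\label{s:neck}

Let $(N,g)$ be a compact, connected, orientable $3$-manifold whose boundary $S=S_1\cup\dots\cup S_q$ consists of strictly stable minimal $2$-spheres, and set $A=|S_1|=\max_k|S_k|$. Choose $\varphi>0$ on $S$ with $L\varphi<0$. The graphs of $t\varphi$ foliate a collar of $S$. Using the curves orthogonal to the leaves as coordinate lines, we get
\begin{equation}\label{e:collar}
g=\varphi(x,t)^2\,dt^2+e^{\kappa(x,t)}h_t\qquad\text{on }S\times[0,t_0].
\end{equation}
Here every $h_t$ has the area form $dA$ of $S$. At $t=0$ we have $\kappa=\partial_t\kappa=0$ and $\partial_t^2\kappa=-\varphi L\varphi>0$. For small $t_0$ the leaves with $t>0$ are therefore strictly mean convex. By the maximum principle, the only minimal surfaces contained in the collar are the $S_k$.

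\begin{Lem}\label{l:index}
Let $\Gamma$ be a strictly stable sphere in a closed $3$-manifold. Let $\Sigma_i$ be minimal surfaces disjoint from $\Gamma$ with $\operatorname{dist}(\Sigma_i,\Gamma)\to0$. Then their index goes to infinity, and their curvature is unbounded in every neighborhood of $\Gamma$.
\end{Lem}

\begin{proof}
Otherwise a subsequence has bounded index, or bounded curvature near $\Gamma$. A further subsequence then converges near $\Gamma$, away from finitely many points, to a minimal lamination that is smooth also at those points. This is \cite[Theorem 1.17]{CKM} in the first case and \cite[Appendix B]{CM} in the second.

Each $\Sigma_i$ is connected and is not contained in the collar. So the lamination meets the levels $\{t=c\}$ for arbitrarily small $c>0$, and hence it meets $\Gamma$. No leaf crosses $\Gamma$, so $\Gamma$ is a leaf. Since $\pi_1(\Gamma)$ is finite, Reeb stability shows that the leaves passing near $\Gamma$ are closed and lie in the collar. This is a contradiction.
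\end{proof}

We now attach cylinders to $S$, in a variant of the construction of \cite{So}. Extend $\varphi$ and $h_t$ smoothly to $t\le0$, keeping the area form of $h_t$, so that they are independent of $t$ for $t\le-1$. Fix a smooth $\rho:\RR\to(0,\infty)$ with $0<\rho'\le1$, with $\rho''$ bounded, and with $\rho(t)=t$ for $t\ge1$. For small $\eps>0$ put
\begin{equation}\label{e:geps}
g_\eps=\varphi^2\,dt^2+e^{\kappa(x,\,\eps\rho(t/\eps))}h_t\qquad\text{on }S\times[-1/\eps,t_0].
\end{equation}
This agrees with $g$ for $t\geq\eps$, and all its leaves are strictly mean convex.

Put $l=1+1/\eps$. Continue the metric over $S\times[-l,-l+1]$ so that the area forms of the leaves still increase strictly with $t$ and the last leaves are round and as small as we wish. To do so, take any path of metrics on $S$ and rescale it conformally to have the desired area forms. Then fill in with a union $D$ of $q$ small Euclidean balls. We obtain a closed manifold
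\[
M_\eps=N\cup(S\times[-l,0])\cup D .
\]

The area forms of the leaves with $t\le0$ are at most $(1+o(1))\,dA$ as $\eps\to0$. If $Z$ is a surface in $S_k\times[-l,0]$ and $n(x)$ is the number of its points over $x\in S_k$, then the area and coarea formulas give
\begin{equation}\label{e:area}
|Z|\le(1+o(1))\int_{S_k}n\,dA+C_\eps\int_{-l}^0\operatorname{length}\big(Z\cap(S_k\times\{t\})\big)\,dt .
\end{equation}

Let $\chi:N\to[0,1]$ be smooth and equal to $1$ near $S$, and extend it by $1$ to $M_\eps$.

\begin{Lem}\label{l:confine}
Given $\Lambda$, the following holds for all small $\eps$ and all $\tau\in[0,1]$. Every minimal surface of area at most $\Lambda$ in $(M_\eps,(1+\tau\chi)g_\eps)$ lies in $N\setminus\{t\le\eps\}$. In particular it is minimal for $(1+\tau\chi)g$.
\end{Lem}

\begin{proof}
Shrink $t_0$ so that $\chi=1$ on the collar. Suppose that $V_i$ are counterexamples with $\eps_i\to0$ and $\tau_i\to\tau$. By the maximum principle each $V_i$ reaches $\{t=t_0\}$.

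The metrics \eqref{e:geps} are uniformly bounded in $C^2$. They converge locally in $C^1$ to a metric $g_0$ which equals $g$ on $N$ and equals $\varphi^2dt^2+h_t$ for $t\le0$. By the monotonicity formula the $V_i$ have bounded diameter. A subsequence therefore converges to an integral varifold $V$ that is stationary for $(1+\tau\chi)g_0$. Its support is the Hausdorff limit of the $V_i$. So it is compact and connected, and it meets both $\{t\le0\}$ and $\{t=t_0\}$.

Let $t_*\le0$ be the minimum of $t$ on the support. The leaves $S_k\times\{t_*\}$ are minimal, and the support touches one of them from one side. If $t_*<0$, the metric is smooth near this leaf. If $t_*=0$, then $V$ is supported in $N$ and $g_0$ is $C^1$, so $V$ is also stationary for a smooth extension of $(1+\tau\chi)g$.

In both cases we use the strong maximum principle of Solomon and White in the form \cite[Theorem 4]{Wh1}. It says that if a stationary integral varifold touches a connected minimal hypersurface from one side, then the hypersurface is a connected component of the support. This contradicts connectedness.
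\end{proof}

\section{A family of surfaces of bounded genus}\label{s:family}

We use the singular surfaces of \cite{CL}, \cite{CLW}. These are closed sets $Z$ of finite area that are smooth surfaces outside a finite set $P$ and that, after their isolated points are removed, are the common boundary of two complementary open regions. The genus of $Z$ is that of $Z\setminus P$.

A family $Z_x$ over a finite cubical complex is a \emph{Simon--Smith family} if the area is continuous, the sets $Z_x$ are upper semicontinuous, the sets $P_x$ have bounded cardinality, and $Z_x\to Z_{x_0}$ smoothly away from $P_{x_0}$ as $x\to x_0$. Our surfaces will be zero sets of functions. A \emph{singular zero} of a function is a zero at which its differential vanishes.

By Nash's theorem \cite{Na} we may regard the closed manifold $\hat N=N\cup D$ as a component of a nonsingular real algebraic set. After a small diffeomorphism, the collar coordinate $t$ is a polynomial near $S$. Fix a polynomial $\xi$ that restricts on each $S_k$ to a Morse function with exactly two critical points.

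For metrics near $g$ the spheres $S_k$ persist. After pulling back by diffeomorphisms close to the identity, all these metrics have the same boundary and the same collar coordinates. So the algebraic data can be chosen once for all of them.

The next lemma is proved in Appendix \ref{s:a}. The use of polynomials to get small sweepouts goes back to Gromov and Guth; see \cite{Gu}.

\begin{Lem}\label{l:w}
There is a constant $C_0$ such that for every $j\ge1$ there is a linear map $b\mapsto w_b$ from $\RR^{j+1}$ to polynomials with the following properties for $b\ne0$.
\begin{enumerate}
\item[(a)] The function $w_b$ has finitely many singular zeros on $\hat N$, and $|\{w_b=0\}\cap N|\le C_0\sqrt j$.
\item[(b)] For all $(\alpha,\beta)\in\RR^2$, the restriction of $\alpha+\beta\xi+w_b$ to $S$ has finitely many singular zeros.
\end{enumerate}
\end{Lem}

On the cylinders our surfaces are described by paths in the $(\alpha,\beta)$-plane. For $b\in\SS^j$ let $Q_b(s)=\sum_{i=0}^jb_is^i$. Given $\mu\in(0,1]$, the \emph{piece} from $p$ to $p'$ is the path
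\[
(\alpha(s),\beta(s))=(1-s)\,p+s\,p'+\big(\mu\sin(\pi s)\,Q_b(s),\,0\big),\qquad 0\le s\le1 .
\]
It defines on $S_k\times[0,1]$ the functions
\[
F_s(x)=\alpha(s)+\beta(s)\,\xi(x)+w_b(x).
\]
Let $Z$ be their zero set. Its \emph{slices} are the sets $\{F_s=0\}$. Let $P$ be the set of $(x,s)$ such that $x$ is a singular zero of $F_s$.

\begin{Lem}\label{l:piece}
There are constants $C$ and $\beta_0$, independent of $p,p',b,\mu$, with the following properties.
\begin{enumerate}
\item[(a)] The cardinality of $P$, the number $n(x)$ of points of $Z$ over any $x\in S_k$, and the lengths of the slices are at most $C$. So are the Betti numbers of the part of $Z\setminus P$ over any closed subinterval or point of $[0,1]$.
\item[(b)] Outside a subset of $S_k$ whose area tends to $0$ uniformly as $\mu\to0$, we have $n(x)=1$ if $F_0(x)F_1(x)<0$ and $n(x)=0$ otherwise.
\item[(c)] If $|\beta(s)|\ge\beta_0$, the slice at $s$ is a smooth circle, a point, or empty.
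\end{enumerate}
\end{Lem}

\begin{proof}
The sets in (a) belong to globally subanalytic families with parameters $p,p',b,\mu$ and the subinterval. In such a family there are only finitely many topological types, and the finite members have bounded cardinality \cite{DM}. By Crofton's formula the curves in it have bounded length. By Lemma \ref{l:w}(b) no $F_s$ vanishes identically on $S_k$. So it suffices to check that $P$ and each $n(x)$ are finite.

The function $\sin(\pi s)Q_b(s)$ is entire, nonzero, and has infinitely many zeros. It is therefore not semialgebraic on any interval. Hence $s\mapsto F_s(x)$ is a nonzero analytic function and $n(x)<\infty$.

Consider the pairs $(s,c)$ such that $c$ is a critical value of $(1-s)F_0+sF_1$. They form a semialgebraic set with finite fibers over $s$. If the projection of $P$ to $[0,1]$ were infinite, it would contain an interval. On a subinterval $-\mu\sin(\pi s)Q_b(s)$ would then be semialgebraic, which is impossible. Each slice contains finitely many points of $P$ by Lemma \ref{l:w}(b). This proves (a).

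For (b), let $C'$ bound the $C^1$ norms of the functions $\sin(\pi s)Q_b(s)$ on $[0,1]$, and suppose that $|F_0(x)|,|F_1(x)|>C'\mu$. If the two signs agree, then $F_s(x)$ has no zero. If they differ, it is strictly monotone in $s$. The functions $\alpha+\beta\xi+w_b$ lie in a fixed finite dimensional space of analytic functions on $S_k$, and their norms are bounded below by Lemma \ref{l:w}(b) and compactness. So the set where one of them has modulus at most $C'\mu$ has uniformly small area.

Finally, for large $|\beta|$ the function $\xi+w_b/\beta$ is Morse with two critical points. This gives (c).
\end{proof}

We can now state the main step. Let $I_1,\dots,I_K$ be the intervals obtained by dividing $[-l+1,-1]$ into $K$ equal parts. For $\Omega\subset M_\eps$ define $v(\Omega)\in\RR^K$ by letting $v_i(\Omega)$ be the mean of $\mathbf 1_\Omega-\mathbf 1_{M_\eps\setminus\Omega}$ over $S_1\times I_i$ with respect to $dA\,dt$.

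\begin{Pro}\label{p:family}
There are integers $j$ and $G$, the same for all metrics near $g$, with the following property. For every $K>j$ and all small $\eps$ there are a symmetric compact domain $Y\subset\SS^K$ and smooth functions $u_a$ on $M_\eps$, continuous in $a\in Y$ and with $u_{-a}=-u_a$, such that:
\begin{enumerate}
\item[(1)] The sets $Z_a=\{u_a=0\}$ form a Simon--Smith family of genus at most $G$ over $Y/\pm$.
\item[(2)] $|Z_a|\le(K+j)A$ for $a\in Y$, and $|Z_a|\le(K-1)A$ for $a\in\partial Y$.
\item[(3)] Let $\psi_a=\psi_{-a}$ be a continuous family of diffeomorphisms, equal to the identity on $\partial Y$. Then $v(\psi_a(\{u_a>0\}))=0$ for some $a\in Y$.
\end{enumerate}
\end{Pro}

\begin{proof}
We choose $j$ in the proof of (2), independently of $K$. Once $K$ is given, we choose in order the constants $R_0$, $\mu$, $R_1$, $R$, then $\eps$ and the radius of $D$, and finally $\eta$. We call a smooth homeomorphism of an interval \emph{flat} at a point if all its derivatives vanish there. The ones we use are diffeomorphisms away from the points where they are flat.

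\medskip
\noindent\underline{The path}.
For $a=(a_0,\dots,a_K)\in\SS^K$ write $a''=(a_{K-j},\dots,a_K)$. Set
\[
Y=\{a:|a''|\ge\mu/R\},\qquad b=a''/|a''|\in\SS^j .
\]
For $a\in Y$ define the vertices
\[
p_i=\big(Ra_i,\,R_0Q_b(i)\big)\quad\text{for }i<K-j,\qquad p_i=(Ra_i,0)\quad\text{for }i\ge K-j .
\]
Let $\gamma_a=(\alpha_a,\beta_a):[0,K]\to\RR^2$ run on $[i,i+1]$ through the piece from $p_i$ to $p_{i+1}$. We reparametrize each piece by a fixed homeomorphism that is flat at both ends, so that $\gamma_a$ is smooth.

Call a piece \emph{good} if $|\beta|\ge\beta_0$ along it, and \emph{bad} otherwise. The polynomial $Q_b$ has at most $j$ zeros, so it vanishes on at most $2j$ of the intervals $[i,i+1]$. Since $\SS^j$ is compact, we can fix $R_0$ so that every $\gamma_a$ has at most $3j+1$ bad pieces.

Let $\bar\alpha_a$ be $\alpha_a$ without the sine terms. It interpolates the numbers $Ra_i$ monotonically on each $[i,i+1]$, and it is defined for all $a\in\SS^K$. Choose $R_1>1$, independent of $R$, so that $\alpha_a+\beta_a\xi+w_b$ is nonzero and has the sign of $\bar\alpha_a$ wherever $|\bar\alpha_a|\ge R_1$. Then take $R>(R_1+1)\sqrt{K+1}$, so that $\max|\bar\alpha_a|>R_1+1$ for every $a$.

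\medskip
\noindent\underline{The functions}.
We spread the path over the cylinders, stretching only the parts where the slices are empty. Each coordinate $a_i$ thus gives a layer a sign and a length, much as in the theorem of Hobby and Rice \cite{HR}.

Let $J_k$ be the interval $[-l+\eta,-\eta]$ of the $k$-th cylinder, and let $J$ be the concatenation of $J_1,\dots,J_q$. Fix a smooth even function $\zeta\ge0$ that vanishes exactly on $[-R_1,R_1]$. Define a diffeomorphism $[0,K]\to J$ by
\[
\frac{dt}{ds}=c_a\big(c+\zeta(\bar\alpha_a(s))\big),
\]
where $c>0$ and $c_a$ is the normalizing constant. The integrals $\int\zeta(\bar\alpha_a)$ are bounded below. So for small $c$ the image of $\{|\bar\alpha_a|\le R_1\}$ has length at most $\eta$ for all $a$.

Compose the inverse map with a fixed homeomorphism of $J$ that fixes the ends of the $J_k$, is flat there, and is the identity at distance $\eta$ from them. Call the result $s_a:J\to[0,K]$. It is continuous and even in $a\in\SS^K$.

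On $S_k\times J_k$ put
\[
u_a(x,t)=\alpha_a(s_a(t))+\beta_a(s_a(t))\,\xi(x)+w_b(x).
\]
On each of the $2q$ remaining end zones, use in the same way the piece that joins the adjacent value of $\gamma_a\circ s_a$ to the origin, parametrized flatly at both ends. On $N\cup D$ put $u_a=w_b\circ\Theta$. Here $\Theta(x,t)=(x,\theta(t))$, where $\theta$ fixes $0$, is flat there, and is the identity for $|t|\geq\eta$.

Flatness makes $u_a$ smooth across all the junctions. It is odd in $a$ and depends continuously on $a$ in $C^\infty$. The set of $t$ for which a cylinder has a nonempty slice has length $O(\eta)$. Counting twice the pieces that are divided between two cylinders, there are at most $K+3q-1$ pieces or parts of pieces.

\medskip
\noindent\underline{Proof of (2)}.
The map $\Theta$ preserves the $t$-lines and permutes the slices, and the slices of $\{w_b=0\}$ near $S$ have bounded length. The analogue of \eqref{e:area} in the collar and Lemma \ref{l:w}(a) give $|Z_a\cap N|\le C_1\sqrt j$ for small $\eps$ and $\eta$, with $C_1$ independent of $j$ and $K$. Fix $j$ so that
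\[
C_1\sqrt j+3qA\le(j-1)A
\]
for all metrics near $g$.

The area in $D$ is as small as we wish, and so is the last term of \eqref{e:area}. By Lemma \ref{l:piece}, each piece contributes at most $A+o(1)$ to $\int n\,dA$ as $\mu\to0$. This gives the first bound.

On $\partial Y$ the last $j+1$ vertices are within $\mu$ of the origin. On the $j$ pieces between them, $F_0F_1<0$ is possible only where $|w_b|\le\mu$. These pieces contribute $o(1)$, so
\[
|Z_a|\le(K-j+3q-1)A+C_1\sqrt j+o(1)\le(K-1)A .
\]

\medskip
\noindent\underline{Proof of (1)}.
Let $P_a$ consist of the singular zeros of the slices in the cylinders and the singular zeros of $w_b$, transported by $\Theta^{-1}$. Its cardinality is bounded on $Y$, and $du_a\ne0$ on $Z_a\setminus P_a$. This gives the separation property and the smooth convergence away from $P_a$.

Area cannot concentrate at a point. In the cylinders this follows from \eqref{e:area} applied to small boxes and from Lemma \ref{l:piece}(a). In $N\cup D$ it follows from Crofton's formula and the same inequality in the collar. Hence the area is continuous, and we have a Simon--Smith family.

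To bound the genus, cut $M_\eps$ along slices into \emph{bad parts} and \emph{good runs}. The bad parts are $N$, $D$, the end zones, and the bad pieces or their parts. The good runs are the intervals of the cylinders between them. The numbers of bad parts and good runs are bounded in terms of $j$ and $q$.

The surface $Z_a\setminus P_a$ is transverse to the slices. By Lemma \ref{l:piece}(c), its part in a good run is a disjoint union of annuli, and at most two of these reach the ends of the run. The other annuli are components of genus zero.

The remaining components are obtained by gluing a bounded number of surfaces along a bounded number of arcs and circles. Each of these surfaces has bounded Betti numbers, by Lemma \ref{l:piece}(a) and the same fact for the algebraic sets $\{w_b=0\}$. By Mayer--Vietoris the genus is at most a constant $G$ that depends only on $j$, $q$ and the algebraic data. In particular it does not depend on $K$.

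\medskip
\noindent\underline{Proof of (3)}.
Let $\sigma:\RR\to[-1,1]$ be continuous, odd, and equal to $1$ on $[R_1,\infty)$. Let $\bar v_i(a)$ be the mean of $\sigma(\bar\alpha_a\circ s_a)$ over $I_i\subset J_1$. Then $\bar v:\SS^K\to\RR^K$ is continuous and odd. For small $\eta$ we have, in the maximum norm,
\[
|v(\{u_a>0\})-\bar v(a)|\le\tfrac14\qquad\text{on }Y .
\]

If $|a''|\le\mu/R$, then $|\bar\alpha_a|<R_1$ on $[K-j,K]$. So $\bar\alpha_a$ passes between the levels $R_1$ and $-R_1$ fewer than $K$ times. On some $I_i$ the function $\sigma(\bar\alpha_a\circ s_a)$ is then constantly $1$ or constantly $-1$ outside a set of length $O(\eta)$. Thus $|\bar v(a)|\ge\frac34$.

Define $V(a)=v(\psi_a(\{u_a>0\}))$ on $Y$. Extend $V-\bar v$ from $\partial Y$ to $\SS^K\setminus Y$ as a continuous odd map of norm at most $\frac14$. This extends $V$ to a continuous odd map $\SS^K\to\RR^K$ with no zeros outside $Y$. By the Borsuk--Ulam theorem it has a zero.
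\end{proof}

\section{Min-max; proofs of Theorems \ref{t:main} and \ref{t:psc}}\label{s:minmax}

We use the Simon--Smith theorem \cite{CD}, with the genus bound of Ketover \cite{Ke} and the multiplicity one theorem of Wang and Zhou \cite{WZ}. Chu and Li \cite{CL} extended these to singular families; see \cite[Theorem 2.13]{CLW}.

\begin{Thm}\label{t:ss}
Let $\{Z_x\}_{x\in X}$ be a Simon--Smith family of genus at most $G$ in a closed orientable $3$-manifold $M$, and let $X_0\subset X$ be a subcomplex. Set
\[
W=\inf_\psi\max_{x\in X}|\psi(1,x)(Z_x)| ,
\]
where $\psi:[0,1]\times X\to\operatorname{Diff}(M)$ is continuous and is the identity on $\{0\}\times X$ and on $[0,1]\times X_0$. Suppose that $W>0$ and $W>\max_{X_0}|Z_x|$.

Then $W=\sum m_i|V_i|$ for positive integers $m_i$ and disjoint minimal surfaces $V_i$. A two-sided $V_i$ has genus at most $G$, and it has $m_i=1$ if it is unstable. A one-sided $V_i$ has a stable double cover.
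\end{Thm}

In \cite{CLW} this is stated with $X_0=\emptyset$, and for smooth surfaces the relative form is in \cite[\S7]{WZ}. The subcomplex does not affect the proof. A minimizing sequence is deformed only in the pull-tight and in the combinatorial argument that makes it almost minimizing in annuli. In both steps the isotopies can be taken to be the identity wherever the area is below a fixed level less than $W$, and hence on $X_0$. For the same reason, members of area zero can be cut out of $X$.

\begin{Pro}\label{p:width}
Let $N,\chi,j,G$ be as above and let $K>j$. There is a continuous function $W$ on $[0,1]$ with
\[
(1+\tau)(K-1)A<W(\tau)\le(1+\tau)(K+j)A
\]
and $W(\tau)=\sum m_i|V_i|$. Here the $V_i$ are minimal surfaces in the interior of $(N,(1+\tau\chi)g)$ with the properties listed in Theorem \ref{t:ss}.
\end{Pro}

\begin{proof}
Let $W(\tau)$ be the width of the family of Proposition \ref{p:family}, relative to $\partial Y/\pm$, in the metric $(1+\tau\chi)g_\eps$. It is continuous in $\tau$, and the upper bound follows from part (2) of that proposition. By part (3), every competitor has a member bounding a set $\Omega$ with $v(\Omega)=0$. We may assume that this member has area at most $\Lambda=3(K+j)A$.

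Fix a small $\delta>0$. By the coarea formula, the slices of $\partial\Omega$ in $S_1\times[-l+1,-1]$ have length at most $\delta$, except for a set of $t$ of measure at most $C\Lambda/\delta$. By the isoperimetric inequality on $S_1$, each of the remaining slices of $\Omega$ is empty or full up to area $C\delta^2$.

Since $v_i(\Omega)=0$ and $|I_i|\to\infty$ as $\eps\to0$, both kinds of slice occur in every $I_i$. Hence the projection of $\partial\Omega\cap(S_1\times I_i)$ covers $S_1$ up to area $C\delta^2$. The leaves there have area form at least $(1+\tau)\,dA$, so
\begin{equation}\label{e:lower}
|\partial\Omega\cap(S_1\times[-l,0])|\ge(1+\tau)KA-o(1)\qquad\text{as }\eps\to0 .
\end{equation}
On $\partial Y$ the area is at most $(1+\tau)(K-1)A$. So Theorem \ref{t:ss} applies, and Lemma \ref{l:confine} places the $V_i$ in the interior of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
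We use the perturbation argument of Irie--Marques--Neves \cite{IMN}, as Song and Zhou do in \cite{SZ}. Consider a metric with a strictly stable sphere $\Gamma$. Choose a neighborhood $\cU$ of it in which $\Gamma$ persists as a strictly stable sphere $\Gamma(g)$ and in which $j$ and $G$ are fixed. Here $N$ is a component of the manifold cut along $\Gamma(g)$, so $q\le2$.

Let $\cO_m$ be the set of $g\in\cU$ that have a nondegenerate minimal surface $V$ such that
\[
0<\operatorname{dist}(V,\Gamma(g))<1/m
\]
and $V$ is either stable or orientable of genus at most $G$. This set is open by the implicit function theorem.

To see that it is dense, let $g\in\cU$ be bumpy. Let $\chi:M\to[0,1]$ equal $1$ near $\Gamma(g)$ and be supported within distance $1/(2m)$ of it. Fix an arbitrarily small $\tau_0>0$, and take $K$ so large that
\[
K+j<(1+\tau_0)(K-1).
\]
Then $W(0)<W(\tau_0)$ in Proposition \ref{p:width}, so $W([0,\tau_0])$ is uncountable.

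Minimal surfaces for $(1+\tau\chi)g$ that miss the support of $\chi$ are minimal for $g$. The integer combinations of their areas form a countable set. Hence for some $\tau\le\tau_0$ one of the $V_i$ meets the support of $\chi$.

Now multiply the metric by $e^{cf}$, where $c>0$ is small, $f=\operatorname{dist}(\cdot,V_i)^2$ near $V_i$, and $f=0$ near $\Gamma(g)$. The surface $V_i$ stays minimal, and all its Jacobi eigenvalues increase by the same small amount. It becomes nondegenerate, and it stays stable if it was stable. The new metric is in $\cO_m$. Thus $\cO_m$ is dense in $\cU$.

If $g\in\bigcap_m\cO_m$, then Lemma \ref{l:index} applies to the resulting surfaces. Their index goes to infinity, so all but finitely many are orientable of genus at most $G$. A subsequence has fixed genus.

Finally, countably many such neighborhoods $\cU$, with their spheres $\Gamma(\cdot)$, cover all pairs consisting of a metric and a strictly stable sphere. In a bumpy metric every stable sphere is strictly stable. Removing the non-bumpy metrics and the countably many meager sets $\cU\setminus\bigcap_m\cO_m$ proves the theorem.
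\end{proof}

\begin{proof}[Proof of Theorem \ref{t:psc}]
When $\Scal>0$, every two-sided stable minimal surface is a sphere, with uniform area and curvature bounds. The same holds for stable double covers. So the stable spheres form a compact set, also when the metric varies. This shows that the strict stability hypothesis is open. It is dense by \cite{Wh2}.

Under this hypothesis there are finitely many stable spheres. Cut $M$ along a maximal disjoint collection of them, and let $N$ be a component. Its interior contains no two-sided stable minimal surface, and no one-sided one with a stable double cover. Hence the surfaces $V_i$ of Proposition \ref{p:width}, with $\tau=0$, are two-sided and unstable and have multiplicity one.

We claim that there is only one of them. Otherwise some component of $N$ cut along the $V_i$ has two of them, say $V_1$ and $V_2$, in its boundary. Push its unstable boundary components inward by their first eigenfunctions. They become strictly mean convex, so we can minimize area in the integral homology class of $V_1$ in this domain. The minimizer is a union of two-sided stable surfaces. An arc from $V_1$ to $V_2$ that avoids $\partial N$ intersects the class once. So one of these surfaces is not a component of $\partial N$, and it lies in the interior of $N$. This is a contradiction.

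We have found a minimal surface of genus at most $G$ with area between $(K-1)A$ and $(K+j)A$. When $\Scal>0$, an index bound implies an area bound by \cite[Theorem 1.3]{CKM}. Hence the index goes to infinity with $K$.
\end{proof}

\section{Prescribing the genus; proof of Theorem \ref{t:genus}}\label{s:genus}

When $N$ has a sufficiently simple shape, a simpler family suffices. Let $q=1$. Let $w$ be a smooth function on $\hat N$ that is linear on the ball $D$, and let $\xi=w|_S$. Repeat the construction of Section \ref{s:family} with $\beta=0$, with $w$ in place of $w_b$, and with $1$ in place of $Q_b$. The slices are now level sets of $\xi$. So Lemma \ref{l:piece} holds without any algebraic assumption, and every slice is a circle, a point, or empty.

For $a\in\SS^K$ use the vertices $\alpha_i=Ra_i$, $0\le i\le K$. We omit the end zone next to $D$ and put $u_a=\alpha_K+w\circ\Theta$ on $D$. On $N$ there are two options:
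\begin{itemize}
\item \emph{Free:} omit the other end zone too, and put $u_a=\alpha_0+w\circ\Theta$.
\item \emph{Fixed:} put $u_a=w$, where $w$ is independent of $t$ near $S$, and use the piece from $0$ to $\alpha_0$ in the end zone.
\end{itemize}
The parameter space is
\[
X=\{a\in\SS^K:(-1)^i\alpha_i\ge-R_1\text{ for all }i\},
\]
with $X_0=\partial X$. By the choice of $R$, the sets $X$ and $-X$ are disjoint.

\begin{Lem}\label{l:simple}
The $K$ pieces between the vertices contribute area at most $KA+o(1)$ on $X$, and at most $(K-1)A+o(1)$ on $\partial X$. Every competitor relative to $\partial X$ has a member bounding a set $\Omega$ with $v(\Omega)=0$.
\end{Lem}

\begin{proof}
Let $y_i\in[0,1]$ be the fraction of the area of $S$ on which $(-1)^i(\alpha_i+\xi)>0$. By Lemma \ref{l:piece}(b), the $i$-th piece contributes, up to $o(1)$, at most
\[
A\,|y_i+y_{i-1}-1|\le A\,(1-|y_i-y_{i-1}|).
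\]
If $a$ is not in the interior of $X\cup-X$, there are indices $i,i'$ with $(-1)^i\alpha_i\ge R_1$ and $(-1)^{i'}\alpha_{i'}\le-R_1$. Then $y_i=1$ and $y_{i'}=0$, which gives the bound on $\partial X$.

For such $a$ the vertices do not alternate between $[R_1,\infty)$ and $(-\infty,-R_1]$. So $\bar\alpha_a$ passes between the levels $\pm R_1$ fewer than $K$ times, and $|\bar v(a)|\ge\frac34$. Extend the map $V$ from $X$ to $-X$ by oddness, and argue as in the proof of Proposition \ref{p:family}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:genus} for $\gen=0$]
Let $N$ be the ball of radius $r_0$ with the metric $dr^2+\lambda(r)^2g_{\SS^2}$. For a small $\delta>0$ we choose $r_0\le\pi/2+10\delta$ and $\lambda$ so that
\begin{gather*}
\lambda=\sin r\ \text{ for }r\le\pi/2+\delta,\qquad\lambda'<0\ \text{ on }(\pi/2,r_0),\\
\lambda'(r_0)=0<\lambda''(r_0),\qquad\lambda''\le1/4 .
\end{gather*}
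Then $\Scal>0$, the boundary is strictly stable, and $A$ is close to $4\pi$. The metric extends to any closed $M$. It also extends with $\Scal>0$ to a round cylindrical end. So by \cite{GL}, \cite{SY} it extends with $\Scal>0$ to any $M$ that carries such a metric.

The interior of $N$ contains no stable minimal surface; compare \cite[Lemma 2.1]{QY}. Indeed, the rotations give Jacobi fields of mean zero, which must vanish on a stable surface. The surface would then be the sphere $\{r=\pi/2\}$, which is unstable. The same conclusion holds for nearby metrics, by compactness of stable spheres and the maximum principle in the collar.

Use the free option, with $w$ a linear function of the normal coordinates on $N$. The family has genus zero. Since $\lambda\le r$, the level discs of $w$ have area at most $\pi r_0^2<8<A$. By Lemma \ref{l:simple} and \eqref{e:lower}, for all nearby metrics the width lies between $KA-o(1)$ and $KA+8$, while the area on $\partial X$ is at most $(K-1)A+8$.

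The proof of Theorem \ref{t:psc} now gives minimal spheres in $N$ with area and index going to infinity. For the index we may regard $N$ as a domain in a $3$-sphere with $\Scal>0$, so the rest of $M$ plays no role.
\end{proof}

Now let $\gen\ge1$ and let $(\Sigma,h)$ be a closed surface of genus $\gen$. Give $\Sigma\times\RR$ the metric $dz^2+\lambda(z)^2h$. Here $\lambda$ is even, $\lambda(0)=1$, $\lambda'>0$ for $z>0$, and $\lambda(z)=|z|$ for large $|z|$.

Let $B_r$ denote the balls about a point $o\in\Sigma\times\{0\}$. For $0<\delta'\ll\delta\ll1$, modify the area forms of the concentric spheres in $B_\delta\setminus B_{\delta-\delta'}$. We do this so that they remain strictly mean convex, except for $S=\partial B_{\delta-\delta'}$, which becomes minimal and strictly stable. The change is $C^0$ small when $\delta'$ is small, and we keep the symmetry $z\mapsto-z$.

Embed $N_0=\{|z|\le1\}\setminus B_{\delta-\delta'}$ in a ball of $M$ and extend the metric. Let $\cU$ be a small neighborhood of the result, chosen after $\delta$ and $\delta'$. For metrics in $\cU$, the maximum principle confines the minimal surfaces in the interior of $N_0$ to $\{|z|\le2\delta\}$. It also shows that none of them is contained in $B_{r_1}$, where $r_1>0$ is small and independent of $\delta$.

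\begin{Lem}\label{l:low}
If $\delta$ and $\cU$ are small enough, then every minimal surface in the interior of $N_0$ has genus at least $\gen$.
\end{Lem}

\begin{proof}
Let $V$ have smaller genus. Then $H^1(\Sigma;\ZZ)\to H^1(V;\ZZ)$ has a kernel, so $V$ lifts to a closed surface in an infinite cyclic cover. Let $V^\circ$ be the part of the lift outside the lifts of $B_{r_1}$. It is nonempty and compact, while the cover is not compact. So there is a point of the central leaf $\{z=0\}$ whose distance from $V^\circ$ is exactly $1$.

Suppose that this happens for a sequence with $\delta\to0$, the metrics converging smoothly to the warped product away from $o$. Pass to the universal cover, and translate these points into a fixed compact set. Let $\Pi$ be the central plane with the lifts of $o$ removed; it is connected. The preimages of the lifted surfaces subconverge in the Hausdorff sense to a closed subset $E$ of the central plane, with $\emptyset\neq E\cap\Pi\ne\Pi$.

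Hence there is a small closed disc in $\Pi$ that meets $E$ in exactly one point $y$, which lies on its boundary. Let $r$ be the distance in $\Pi$ from its center, and put $f=e^{-cr^2}$. Then $f|_E$ has a strict maximum at $y$, and $\Delta_\Pi f(y)>0$ for large $c$.

The central plane is totally geodesic. So for large $C$ the Hessian of $f+Cz^2$ has positive trace on every $2$-plane near $y$. But this function has a local maximum near $y$ on the minimal surfaces of the sequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:genus} for $\gen\ge1$]
Fix a metric in $\cU$, an integer $K$, and an area bound $\Lambda$ that exceeds the areas of the family below for all $\tau\le1$. Extend the metric of $N_0$ to $\{|z|\le R_2\}$ by interpolating with the warped product, keeping the levels of $z$ strictly mean convex for $|z|\geq2\delta$. Close off the two ends with handlebodies that carry $R_2^2$ times a fixed metric, conical near the boundary. Call the result $N$.

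Let $E_\pm$ be the union of $\{R_2/2\le\pm z\le R_2\}$ and the adjacent handlebody. For large $R_2$, monotonicity shows that minimal surfaces of area at most $\Lambda$ miss $E_\pm$. By the maximum principle they lie in $N_0$.

Use the fixed option. Take for $w$ a function with the sign of $z$ whose zero set in $N$ is the central leaf, cut out transversally. The family has genus at most $\gen$. Let $O$ be the area, in the model metric, of the central leaf minus $B_\delta$.

The extra piece contributes about $A/2$ at most, since $\xi$ bisects $S$ in the model. If $\delta'$, $\cU$ and $\tau\le\tau_0$ are small, Lemma \ref{l:simple} bounds the areas in the metric $(1+\tau\chi)g_\eps$ by
\begin{align*}
&O+A/10+(1+\tau)(K+\tfrac12)A\quad\text{on }X,\\
&O+A/10+(1+\tau)(K-\tfrac12)A\quad\text{on }\partial X .
\end{align*}

Consider a competitor with areas at most $\Lambda$. By the isoperimetric inequality, each of its regions $\Omega$ fills a fraction $O(R_2^{-3})$ or $1-O(R_2^{-3})$ of the volume of $E_+$, and likewise of $E_-$. By continuity the alternative is the same as on $\partial X$. So $\Omega$ nearly fills $E_+$ and nearly misses $E_-$.

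Hence $\partial\Omega\cap N$ meets all the $z$-lines that avoid $B_\delta$, except for a set of small area. In the model, projection to the central leaf does not increase area. Together with \eqref{e:lower} this gives
\[
W(\tau)\ge O-A/10+(1+\tau)KA .
\]

Thus Theorem \ref{t:ss} applies, and $W(\tau)-(1+\tau)KA$ is bounded independently of $K$. The surfaces $V_i$ lie in the interior of $N_0$, so they are orientable. By Lemma \ref{l:low} they have genus exactly $\gen$. The proof of Theorem \ref{t:main} now applies, with $\cO_m$ defined by surfaces of genus $\gen$.
\end{proof}

\section{Metrics on the $3$-torus}\label{s:torus}

The tori of Theorem \ref{t:torus} get their index by passing many times between the two sides of a closed leaf, in the spirit of the examples of \cite{CH}. KAM theory lets us create this situation near every metric of an open set.

\begin{proof}[Proof of Theorem \ref{t:torus}]
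Call a surface in $\TT^3$ \emph{shallow} if all its tangent planes make an angle less than $\pi/4$ with the horizontal. A closed shallow surface lifts to an entire graph with bounded gradient. So for any fixed metric, elliptic estimates bound the curvature of all shallow minimal surfaces. By \cite[Appendix B]{CM}, their limits are smooth laminations.

Fix a linear foliation with small Diophantine slope. Moser's stability theorem \cite{Mo} gives a neighborhood $\cU$ of the flat metric in which every metric has a smooth minimal foliation. It is the image of the linear one under a diffeomorphism $C^1$ close to the identity, so its leaves are shallow.

Let $\cO_m\subset\cU$ be the open set of metrics that have a nondegenerate shallow minimal torus of index at least $m$. It suffices to show that $\cO_m$ is dense.

\medskip
\noindent\underline{Changing the foliation}.
Let $g\in\cU$, and let $\cF$ be its minimal foliation, with unit normal $\nu$. The form $\omega=\iota_\nu\mathrm{vol}_g$ is closed. Given a foliation $\cF'$ that is $C^\infty$ close to $\cF$, define a metric $g'$ as follows. Declare $\nu$ to be a unit normal of $\cF'$, and rescale $g$ conformally on the leaves of $\cF'$ so that their area form is $\omega$. Then $\iota_\nu\mathrm{vol}_{g'}=\omega$. So $\nu$ is divergence free and $\cF'$ is minimal for $g'$; compare \cite{Su}. Moreover $g'$ depends continuously on $\cF'$ and equals $g$ when $\cF'=\cF$.

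We first replace the slope of $\cF$ by a nearby rational one. In suitable coordinates $(x,y,z)$ on $\TT^3$ the new foliation is $dz=0$. Fix a small $\eps>0$. For $c\in[0,1]$ let $\cF_c$ be the foliation
\[
dz=v(z)\,dx,\qquad v(z)=\eps\,(\sin^2\pi z+c),
\]
and let $g_c$ be the corresponding metric. The $g_c$ are as close to $g$ as we wish and converge to $g_0$ as $c\to0$. The leaves of $\cF_c$ are shallow in the original coordinates.

For $c>0$, the coordinate $x$ increases along a leaf by $1/(\eps\sqrt{c(1+c)})$ while $z$ increases by $1$. Choose $c$ so that this number equals $n+1/m$ with $n$ a large integer; thus $c$ is small. The leaf $\Sigma$ through $(0,0,\frac12)$ is then an embedded torus. The set $\Sigma\setminus\{z=0\}$ consists of $m$ annuli, given for $0<z<1$ by
\[
x-X_c(z)\in\tfrac1m\ZZ,\qquad X_c(z)=\int_{1/2}^z\frac{dz'}{v(z')} .
\]

\medskip
\noindent\underline{Creating index}.
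Translation in $x$ permutes the leaves of $\cF_c$. So $J=g_c(\partial_x,\nu)$ is a Jacobi field on $\Sigma$, and $|J|$ is comparable to $v$, uniformly in $c$. On $\Sigma$ we also have $|\nabla z|\le Cv$, and the area element is comparable to $dy\,dz/v$.

On one of the $m$ annuli let $f=\min\{1,z/\delta,(1-z)/\delta\}$, and let $f=0$ on the others. The second variation of area in the direction $Jf$ is
\begin{equation}\label{e:second}
\int_\Sigma J^2|\nabla f|^2\le C\int_0^1v^3\,(f')^2\,dz\le C\,(\delta^2+c)^3/\delta .
\end{equation}

Take a cutoff function $\zeta\ge0$ supported in $(\frac14,\frac34)$ with $\zeta(\frac12)=1$, and put
\[
\psi_c=-\zeta(z)\sin^2\big(\pi m\,(x-X_c(z))\big).
\]
These functions converge smoothly as $c\to0$, and $\psi_c=d\psi_c=0$ along $\Sigma$. So $\Sigma$ is minimal for $e^{2\mu\psi_c}g_c$. The second variation in a direction $u$ changes by
\[
2\mu\int_\Sigma\operatorname{Hess}\psi_c(\nu,\nu)\,u^2 .
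\]
For $u=Jf$ and $\delta<1/4$ this is at most $-c_1\mu$, where $c_1>0$ is independent of $c$ and $\delta$.

Choose $\mu>0$ so small that the new metric stays close to $g$ for all small $c$. Then choose $\delta$, and finally $c$, so that \eqref{e:second} is less than $c_1\mu/2$. The $m$ annuli give $m$ negative directions whose supports have disjoint interiors. Hence the index is at least $m$.

By unique continuation the Jacobi eigenvalues are strictly decreasing in $\mu$. A slight increase of $\mu$ therefore makes $\Sigma$ nondegenerate, and the resulting metric is in $\cO_m$.
\end{proof}

\section{What remains open}\label{s:questions}

The metrics of Theorem \ref{t:torus} have no minimal spheres or projective planes, by the maximum principle applied to the lifted foliation. So the converse of Theorem \ref{t:main} fails on $\TT^3$. We expect, but have not proved, that it holds for positive scalar curvature. With Theorem \ref{t:psc} this would give a complete dichotomy for bumpy metrics.

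\vskip2mm
\noindent{\bf Question 1}: If $\Scal>0$ and there is no stable sphere, is the index bounded in every genus?
\vskip2mm

The examples of \cite{CDL} have $\Scal>0$ in every prescribed genus. Our open sets have $\Scal>0$ and prescribed genus only when $\gen=0$, because the proof for $\gen\geq1$ confines the surfaces near a stable surface of genus $\gen$.

\vskip2mm
\noindent{\bf Question 2}: In Theorem \ref{t:main}, can $\gen$ be any sufficiently large integer? Does the theorem hold for every metric in which $\Gamma$ is strictly stable?
\vskip2mm

Finally, our method does not locate the points of $\Gamma$ at which the curvature blows up. In \cite{CDL} there are exactly two.

\appendix

\section{Proof of Lemma \ref{l:w}}\label{s:a}

Let $\mathcal P_d$ be the space of restrictions to $\hat N\subset\RR^n$ of polynomials of degree at most $d$. Its dimension is at least $\binom{d+3}{3}\ge d^2$. Take $d=\lceil\sqrt{j+1}\,\rceil$ and an injective linear map $b\mapsto w^0_b$ from $\RR^{j+1}$ to $\mathcal P_d$. Choose $d'\ge d$ so large that $\mathcal P_{d'}$ realizes arbitrary $1$-jets at any $k=j+4$ distinct points. Let $H=\operatorname{Hom}(\RR^{j+1},\mathcal P_{d'})$.

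Consider the tuples $(w,b,x_1,\dots,x_k)$ with $w\in H$ and $b\ne0$, in which the $x_i$ are distinct singular zeros of $w_b$ on $\hat N$. They form a manifold of dimension
\[
\dim H+(j+1)+3k-4k<\dim H .
\]
Similarly, consider the tuples $(w,b,\alpha,\beta,x_1,\dots,x_k)$ in which the $x_i$ are distinct singular zeros of $(\alpha+\beta\xi+w_b)|_S$. They form a manifold of dimension
\[
\dim H+(j+3)+2k-3k<\dim H .
\]
The projections of both manifolds to $H$ have measure zero. So almost every $w\in H$ has the finiteness properties in (a) and (b).

It remains to prove the area bound for $w$ close to $w^0$. By compactness of $\SS^j$ it suffices to show that
\[
\limsup_{i\to\infty}|\{f_i=0\}|\le Cd
\]
whenever $f_i\in\mathcal P_{d'}$ converge to a nonzero $f\in\mathcal P_d$, with $C$ independent of $d$ and $d'$.

By Crofton's formula, the Euclidean area of $\{f_i=0\}$ is a constant times the integral of $\#(\{f_i=0\}\cap\Pi)$ over the affine subspaces $\Pi$ of codimension two that meet a fixed ball. For almost every $\Pi$, the set $\hat N\cap\Pi$ is a smooth compact curve, possibly empty. By B\'ezout's theorem $f$ has at most $Cd$ zeros on it, counted with multiplicity. Hence so does $f_i$ for large $i$.

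The integrands are bounded by $Cd'$ almost everywhere, so Fatou's lemma gives the claim for the Euclidean metric. On $N$ this metric is uniformly equivalent to all metrics near $g$. \qed

\end{document}
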